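\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cG{{\mathcal G}}
\def\al{\alpha}\def\ga{\gamma}\def\la{\lambda}\def\om{\omega}
\def\ve{\varepsilon}\def\si{\sigma}\def\ka{\kappa}\def\pa{\partial}
\def\pf{\noindent{\bf Proof. }}
\def\epf{\hfill Q.E.D.\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal operators at non-transversal points]{Sharp $L^p$-estimates for maximal operators associated to analytic submanifolds of $\RR^n$ at non-transversal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a real-analytic submanifold of $\RR^n$ of codimension $c$, and let $x^0\in S$ be a point whose affine tangent space contains the origin. We show that the maximal operator associated to the dilates of a neighborhood of $x^0$ in $S$ is bounded on $L^p(\RR^n)$ for every $p>c+1$, however degenerate $S$ may be. The exponent is optimal in every dimension and codimension. For analytic hypersurfaces this proves the conjecture of A.~Iosevich and E.~Sawyer at all non-transversal points, in all dimensions. The case $n=3$, $c=1$, $x^0=0$ is due to E.~Zimmermann.

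If $x^0=0$, the estimate persists when a second supremum is taken over the size of the neighborhood. The arguments need neither resolution of singularities nor decoupling, and they contain a short new proof of the sharp helical maximal theorem.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $S\subset\RR^n$ be a smooth submanifold of dimension $k$, where $1\le k\le n-1$. Denote its surface measure by $d\si$ and fix a density $0\le\rho\in C_0^\infty(S)$. We ask for which $p$ the operator
$$
\M f(x):=\sup_{t>0}\Big|\int_S f(x-ty)\rho(y)\,d\si(y)\Big|,\qquad f\in\mathcal S(\RR^n),
$$
is bounded on $L^p(\RR^n)$.

For the sphere the answer is $p>n/(n-1)$, by the theorems of E.~M.~Stein \cite{St} and J.~Bourgain \cite{B}. C.~D.~Sogge \cite{So} showed that $p>2$ suffices for hypersurfaces with a non-vanishing principal curvature. For non-degenerate curves the range is $p>n$. This was proved for $n=3$ in \cite{KLO} and \cite{BGHS}, for $n=4$ in \cite{GMO}, and recently for all $n$ by S.~Gan, C.~Oh and J.~Shin \cite{GOS}.

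Much less is known when $S$ degenerates. For hypersurfaces, A.~Iosevich and E.~Sawyer \cite{IS} found that $L^p$-boundedness of $\M$ forces
\begin{equation}\label{1.1}
\int_S \operatorname{dist}(y,H)^{-1/p}\rho(y)\,d\si(y)<\infty\quad\mbox{for all affine hyperplanes } H\not\ni0,
\end{equation}
and they conjectured the converse for $p>2$. Call $x\in S$ {\it transversal} if $0\notin x+T_xS$. Near transversal points of surfaces of finite type in $\RR^3$, I.~A.~Ikromov, M.~Kempe and D.~M\"uller \cite{IKM} proved boundedness for $p>\max\{h,2\}$, where $h$ is Varchenko's height. This settles the conjecture at such points for analytic surfaces. In higher dimensions S.~Oh \cite{Oh} obtained the range $p>2$ when $\widehat{\rho d\si}$ decays of order $1/2$. Special classes of hypersurfaces are treated, for instance, in \cite{IS2} and \cite{IT}.

At non-transversal points the height is no longer the relevant quantity. By a delicate resolution of singularities, E.~Zimmermann \cite{Z} proved that for every analytic surface in $\RR^3$ through the origin, $\M$ is bounded for $p>2$ if $\rho$ is supported near the origin. For mixed homogeneous surfaces in $\RR^3$, critical exponents have since been computed in \cite{BLMW} and \cite{LW}. We know of no general theorem of Zimmermann's kind for $n\ge4$. As noted in \cite{BLMW}, even for $n=3$ the known sharp results are confined to surfaces through the origin.

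In this article we treat all non-transversal points, in every dimension and codimension. We put
$$
m:=n-k+1=\operatorname{codim}S+1 .
$$

\begin{assumption}\label{s1.1}
$S$ is real-analytic near $x^0\in S$, and $0\in x^0+T_{x^0}S$.
\end{assumption}

Our main result requires no condition on the curvature or the type of $S$.

\begin{thm}\label{s1.2}
Under Assumption \ref{s1.1} there is a neighborhood $U\subset S$ of $x^0$ such that, for all $\rho\in C_0^\infty(U)$, the operator $\M$ is bounded on $L^p(\RR^n)$ for every $p>m$.
\end{thm}

Neither the exponent nor the analyticity can be relaxed.

\begin{prop}\label{s1.3}
Suppose that $\rho(x^0)>0$.
\begin{enumerate}
\item[(a)] If $S$ is an analytic curve whose germ at $x^0$ lies in no affine hyperplane, then $\M$ is unbounded for $p\le n$.
\item[(b)] For all $k$ and $n$ there are $S$ and $x^0$ as in Assumption \ref{s1.1} for which $\M$ is unbounded for $p\le m$.
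\item[(c)] For every $N\ge2$ there is a smooth surface of finite type in $\RR^3$ through $x^0=0$ for which $\M$ is unbounded for $p\le N$.
\end{enumerate}
\end{prop}

Since \eqref{1.1} is necessary, the case $m=2$ of Theorem \ref{s1.2} yields

\begin{cor}\label{s1.4}
The Iosevich--Sawyer conjecture holds near every non-transversal point of an analytic hypersurface in $\RR^n$, $n\ge2$. For $\rho$ supported near such a point and every $p>2$, condition \eqref{1.1} is satisfied and $\M$ is bounded on $L^p(\RR^n)$.
\end{cor}

If $x^0=0$, we may in addition let the neighborhood shrink.

\begin{thm}\label{s1.5}
If $S$ is analytic and $0\in S$, then there is an $r_0>0$ such that
$$
\M^*f(x):=\sup_{t>0}\ \sup_{0<r<r_0}\ r^{-k}\int_{S\cap\{|y|<r\}}|f(x-ty)|\,d\si(y)
$$
is bounded on $L^p(\RR^n)$ for every $p>m$.
\end{thm}

For fixed $t$ this is the maximal function of Stein and Wainger \cite{SW}. Operators with both parameters were studied in \cite{MR} and \cite{MRZ} for homogeneous hypersurfaces, under curvature or finite type conditions.

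Both theorems come from a criterion for smooth submanifolds. Let $\ga$ be a local parametrization of $S$. We say that $S$ is of {\it finite type} if at each point the derivatives $\pa^\al\ga$, $|\al|\ge1$, span $\RR^n$. Let $\om(u)\in[0,\infty]$ be the least constant such that
\begin{equation}\label{1.2}
|\xi\cdot\ga(u)|\le\om(u)\sum_{1\le|\al|\le m}|\xi\cdot\pa^\al\ga(u)|\quad\mbox{for all }\xi\in\RR^n,
\end{equation}
with $\om(u)=\infty$ if there is none. This function is invariant under linear automorphisms of $\RR^n$, and reparametrizations change it by locally bounded factors.

\begin{thm}\label{s1.6}
Let $S$ be smooth and of finite type, and let $\tau\ge0$. If $\om\in L^{1/\tau}$ near the support of $\rho$ (that is, $\om\in L^\infty$ when $\tau=0$), then $\M$ is bounded on $L^p(\RR^n)$ for every $p>m+\tau$.
\end{thm}

At transversal points this falls short of the expected range. We prove neither the Iosevich--Sawyer conjecture there, nor the related conjecture of Stein, Iosevich and Sawyer on Fourier decay (see \cite{IKM}, \cite{Oh}). We obtain only the following by-product.

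\begin{cor}\label{s1.7}
Let $S$ be an analytic hypersurface in $\RR^n$ and $H=x^0+T_{x^0}S$. If $\operatorname{dist}(\cdot,H)^{-1/\tau}$ is integrable on $S$ near $x^0$, where $\tau>0$, then $\M$ is bounded for $p>\tau+2$, provided $\rho$ is supported near $x^0$.
\end{cor}

\subsection{Outline of the proof and organization of the article}

In Section \ref{uniform} we consider a piece of submanifold of unit size whose derivatives up to order $m$ span $\RR^n$, translated by a vector $a$. Its maximal operator has norm $O((1+|a|)^{1/p})$ for $p>m$. For plane curves this is a special case of \cite[Proposition 3.1]{IKM}. For $k=1$, $m=n$, $a=0$ it is the theorem of \cite{GOS}. We need a uniform version for all $k$, and give an independent proof.

In Section \ref{aux} we show that Assumption \ref{s1.1} makes $\om$ bounded. In Section \ref{stop} a stopping time argument cuts $S$ into cubes which can be rescaled to pieces of the kind just described. The cubes of side $r$ have total measure $O(r^{1-\ve})$, and by \eqref{1.2} their translation vectors have length $O(r^{-m})$. The bounds $r^{1-\ve-m/p}$ can be summed when $p>m$. Theorem \ref{s1.5} is proved in Section \ref{two}.

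The analytic core is deferred to Section \ref{core}. As in \cite{KLO} and \cite{GOS}, we replace the supremum by an $n$-dimensional measure on space-time. We then play an oscillatory sum $F$ against a positive majorant $G$, in the spirit of the high-low method \cite{GSW}. Where $|F|$ is much smaller than $G$, it can be absorbed. Elsewhere the triangle inequality is nearly an equality at most scales, so that phases must line up, and this can happen only on a thin set. The use of near-equality at many scales recalls Dolgopyat's method (see \cite{DJ}) and Hochman's inverse theorem \cite{H}. Here it takes the place of decoupling. Section \ref{rest} contains the proofs of Proposition \ref{s1.3} and Corollary \ref{s1.7}.

\section{Uniform estimates for maximal operators associated to families of finite type submanifolds}\label{uniform}

In this section and in Section \ref{core}, $m\ge2$ is an arbitrary integer and $q:=m+1$. The {\it spectrum} of a function is the support of its Fourier transform. We say that $\ga:\RR^k\to\RR^n$ is of {\it class} $(m,B)$ if $\|\ga\|_{C^{m+1}}\le B$ and
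$$
\max_{1\le|\al|\le m}|\xi\cdot\pa^\al\ga(u)|\ge|\xi|/B\quad\mbox{for } \xi\in\RR^n,\ u\in[-2,2]^k.
$$
Fix $0\le\psi\in C_0^\infty((-2,2)^k)$ with $\psi=1$ on $[-1,1]^k$, and put
$$
A^a_tf(x):=\int f\big(x-t(a+\ga(u))\big)\psi(u)\,du,\qquad a\in\RR^n.
$$

\begin{prop}\label{s2.1}
For $p>m$ there are $C,\ve>0$ such that for all $\ga$ of class $(m,B)$ and all $a\in\RR^n$ the following hold.
\begin{enumerate}
\item[(a)] If $\la\ge2$ and $f$ has spectrum in $\{\la/2\le|\xi|\le2\la\}$, then
$$\big\|\sup_{1\le t\le2}|A_t^af|\big\|_p\le C(1+|a|)^{1/p}\la^{-\ve}\|f\|_p.$$
\item[(b)] For all $f$ we have $\big\|\sup_{t>0}|A_t^af|\big\|_p\le C(1+|a|)^{1/p}\|f\|_p$.
\end{enumerate}
\end{prop}

\subsection{A Nikodym type estimate}

On any $\RR^N$ let $w_\la(y):=\la^N(1+|\la y|^2)^{-N}$. Then
\begin{equation}\label{2.1}
w_\la(y+h)\le(1+\la|h|)^{2N}w_\la(y),\qquad|\nabla^jw_\la|\le C_j\la^jw_\la .
\end{equation}
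If $f$ has spectrum in a ball of radius $O(\la)$, then $|f|\le C|f|*w_\la$. Convolving with a suitable non-negative Schwartz function, we also see that $w_\la$ is comparable to a function with spectrum in $\{|\xi|\le\la/4\}$. In particular we can fix $\chi\sim w_1$ on $\RR$ with spectrum in $[-1,1]$.

For a family $f=(f_u)$ of functions on $\RR^n$, indexed by $u\in[-2,2]^k$, we write
$$
Tf(x,t):=\chi(t)\int f_u(x-t\ga(u))\,du,\qquad\|f\|:=\Big(\int\|f_u\|_q^q\,du\Big)^{1/q}.
$$
We use the same notation for curves, with $u$ replaced by a parameter $s$ in a fixed compact interval $I$. The next result will be proved in Section \ref{core}.

\begin{prop}\label{s2.2}
Given $B,\ve>0$, there are $C,Q$ with the following property. Let $\|\ga\|_{C^{m+1}(I)}\le B$, $\la\ge2$ and $0<\eta<1$. Suppose that each $f_s$ has spectrum in
\begin{equation}\label{2.2}
\Big\{\xi:\ |\xi|\le\la,\ \max_{1\le l\le m}|\xi\cdot\ga^{(l)}(s)|\ge\la/B\Big\}.
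\end{equation}
Then $|Tf|\le\eta\,T(g*w_\la)+H$, where $g_s\ge0$ and
$$
\|g\|\le C(\log\la)^m\|f\|,\qquad\|H\|_{L^q(\RR^{n+1})}\le C\eta^{-Q}\la^{-1/q+\ve}\|f\|.
$$
\end{prop}

Call a positive measure $\nu$ on $\RR^{n+1}$ {\it admissible} if every ball of radius $r\le1$ has measure at most $r^n$. Then $\nu*w_\la$ is a bounded multiple of an admissible measure, and its density is $O(\la)$. If all $f_u$ have spectrum in $\{|\xi|\le\la\}$, then $Tf$ has spectrum in a ball of radius $O(\la)$. Hence, for $p\ge1$,
\begin{equation}\label{2.3}
\|Tf\|_{L^p(\nu)}\le C\|Tf\|_{L^p(\nu*w_\la)}\le C\la^{1/p}\|Tf\|_{L^p(\RR^{n+1})}.
\end{equation}

\begin{cor}\label{s2.3}
Let $\ga$ be of class $(m,B)$, let $\nu$ be admissible, and let the $f_u$ have spectrum in $\{|\xi|\le\la\}$, $\la\ge2$. Then $\|Tf\|_{L^q(\nu)}\le C_{B,\ve}\la^\ve\|f\|$ for every $\ve>0$.
\end{cor}

\pf Let $\N(\la)$ be the best constant in this inequality, taken over all admissible $\nu$. By \eqref{2.3}, $\N(\la)\le C\la^{1/q}<\infty$.

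There is a finite set of unit vectors $e\in\RR^k$ such that each $\pa^\al$, $|\al|\le m$, is a linear combination of the $\pa_e^{|\al|}$. We use a smooth partition of unity in $\xi$, depending on $u$, to split $f$ into $O(\log\la)$ families of norm $O(\|f\|)$. One of them has spectrum in $\{|\xi|\le2\}$ and contributes $O(\|f\|)$. Each other family $f'$ has spectra in the sets
$$
\Big\{|\xi|\le\la',\ \max_{1\le l\le m}|\xi\cdot\pa_e^l\ga(u)|\ge\la'/B'\Big\}
$$
for a fixed $e$ and a fixed $\la'\in[2,4\la]$.

We apply Proposition \ref{s2.2} on each line parallel to $e$ and integrate over these lines. This gives $|Tf'|\le\eta T(g*w_{\la'})+H$, with the same bounds for $g$ and $H$, where $\la'$ replaces $\la$. Now take norms in $L^q(\nu*w_{\la'})$. Since $g_u*w_{\la'}$ is comparable to a function with spectrum in $\{|\xi|\le\la\}$, the first term is controlled by $\N(\la)$. For the second we use that the density of $\nu*w_{\la'}$ is $O(\la')$. Summing over all $f'$, we find that
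$$
\N(\la)\le C\eta(\log\la)^{m+1}\N(\la)+C\eta^{-Q}\la^\ve\log\la .
$$
If $\eta$ is a small multiple of $(\log\la)^{-m-1}$, the first term on the right is absorbed by the left-hand side.
\epf

\subsection{Proof of Proposition \ref{s2.1}}

By interpolation with $p=\infty$ we may assume that $m<p\le q$. We call a symbol $\si(u,\xi)$, supported where $u\in[-2,2]^k$ and $|\xi|\le4\la$, {\it thin} if
$$
\sup_u\|\mathcal F^{-1}\si(u,\cdot)\|_1\le C,\qquad\sup_\xi\int|\si(u,\xi)|\,du\le C\la^{-1/m}.
$$
Let $T_\si f$ be $T$ applied to the family $f_u:=\si(u,D)f$. Plancherel's theorem and \eqref{2.3} give $\|T_\si f\|_{L^2(\nu)}\le C\la^{1/2-1/m}\|f\|_2$. Interpolation between $L^2$ and $L^\infty$ gives $\int\|f_u\|_q^q\,du\le C\la^{-1/m}\|f\|_q^q$. Since $-1/(mq)=1/q-1/m$, Corollary \ref{s2.3} and a further interpolation yield
\begin{equation}\label{2.4}
\|T_\si f\|_{L^p(\nu)}\le C_\ve\la^{1/p-1/m+\ve}\|f\|_p,\qquad 2\le p\le q.
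\end{equation}

We claim that, for $f$ as in (a), $\chi(t)A_t^0f$ is a sum of $O(\log\la)$ terms of the form $T_\si f$ or $t^{-1}T_\si f$ with $\si$ thin. After a partition of unity, the symbol is $\psi'(u)\varphi(\xi/\la)$, where $\psi'$ is supported in a ball $U'$. Moreover, for some $e$ and some $1\le d\le m$, we have $|\xi\cdot\pa_e^d\ga(u)|\sim\la$ whenever $u\in U'$ and $\varphi(\xi/\la)\ne0$. If $d=1$, one integration by parts in the direction $e$ proves the claim.

Let $d\ge2$. For $b=2^j\la^{1/d}\lesssim\la$, $j\ge0$, put $y_l:=b^{-l}\xi\cdot\pa_e^l\ga(u)$. Then $\pa_ey_{l-1}=by_l$. By Rolle's theorem, $y_l$ has at most $d-l$ zeros on each segment in $U'$ parallel to $e$. Therefore
\begin{equation}\label{2.5}
\int_{\{u\in U':\,|y_{l-1}|\le2\}}|y_l|\,du\le C/b\le C\la^{-1/m},\qquad2\le l\le d.
\end{equation}
Choose $\beta_0\in C_0^\infty([-2,2])$ equal to $1$ on $[-1,1]$, and let $\beta(y):=\beta_0(y)-\beta_0(2y)$. We insert the partition of unity which consists of $\beta_0(y_1)$ for $j=0$ and of $\beta(y_1)$ for $j\ge1$. For $j\ge1$ we split further,
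$$
\beta(y_1)=\big(\beta(y_1)-y_1\Psi\big)+y_1\Psi,\qquad\Psi:=\frac{\beta(y_1)}{y_1}\prod_{l=2}^{d-1}\beta_0(y_l).
$$
On the support of $\beta(y_1)-y_1\Psi$ there is an $l$ with $|y_{l-1}|\le2$ and $|y_l|\gtrsim1$. The same holds for the term with $j=0$, since there $|y_d|\sim1$. In the remaining term, an integration by parts replaces $\psi'y_1\Psi$ by
$$
(it)^{-1}\Big(b^{-1}\Psi\,\pa_e\psi'+\psi'\sum_{l=1}^{d-1}y_{l+1}\,\pa_{y_l}\Psi\Big).
$$
In each case \eqref{2.5} gives the second condition for thinness. The first one holds because a fixed $C_0^\infty$-function of linear forms in $\xi$ is the Fourier transform of a measure of bounded mass, and because $y_d\,\varphi(\xi/\la)$ is a normalized bump function of $\xi/\la$. This proves the claim.

Given a measurable function $t(x)\in[1,2]$, let $\nu$ be the image of Lebesgue measure under $x\mapsto(x-t(x)a,t(x))$. The preimage of a ball of radius $r$ lies in the $r$-neighborhood of a segment of length $2r|a|$. Hence $\nu/(C(1+|a|))$ is admissible. Since $A_t^af(x)=A_t^0f(x-ta)$, part (a) follows from \eqref{2.4}.

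For (b), let $f_l$ be the Littlewood--Paley pieces of $f$, so that $\sum_l\|f_l\|_p^p\le C\|f\|_p^p$. By (a) and scaling, for $l\ge1$,
$$
\Big\|\sup_{j\in\ZZ}\ \sup_{2^j\le t\le2^{j+1}}|A^a_tf_{l-j}|\Big\|_p\le C(1+|a|)^{1/p}2^{-\ve l}\|f\|_p,
$$
and this can be summed in $l$. The low frequencies give convolution kernels bounded by $Ct^{-n}(1+|x/t-a|)^{-n-1}$. We treat them as in \cite{IKM}. The corresponding maximal operator has norm $O(1)$ on $L^\infty$. It is also dominated by $C(1+|a|)$ times the Hardy--Littlewood operator formed with the dilates of a tube of radius $1$ around the segment $[-a,a]$. So its weak type $(1,1)$ norm is $O(1+|a|)$, and Marcinkiewicz' theorem completes the proof.
\epf

\section{Auxiliary statements on analytic and polynomial mappings}\label{aux}

In this and the next two sections, $m=n-k+1$. The proof of the first lemma adapts the saturation of lattices used by G\'erard and Levelt \cite{GL} for regular singular differential equations.

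\begin{lemma}\label{s3.1}
Let $\ga$ be an analytic immersion of a neighborhood of $0\in\RR^k$ into $\RR^n$. Then for all $u$ near $0$, all $\xi\in\RR^n$ and $i=1,\dots,k$,
\begin{align}
|\xi\cdot(\ga(u)-\ga(0))|&\le C\sum_{1\le|\al|\le m}|u|^{|\al|}\,|\xi\cdot\pa^\al\ga(u)|,\label{3.1}\\
|\xi\cdot\pa_i\ga(0)|&\le C\sum_{1\le|\al|\le m}|\xi\cdot\pa^\al\ga(u)|.\label{3.2}
\end{align}
In particular, under Assumption \ref{s1.1} the function $\om$ is bounded near $x^0$.
\end{lemma}

\pf If \eqref{3.1} fails, then some point $(0,\xi^0,0)$ lies in the closure of the semianalytic set
$$
\Big\{(u,\xi,\delta):\ |\xi|=1,\ \sum|u|^{2|\al|}(\xi\cdot\pa^\al\ga(u))^2<\delta^2\big(\xi\cdot(\ga(u)-\ga(0))\big)^2\Big\}.
$$
By the curve selection lemma \cite{Lo}, it is the endpoint of an analytic arc in this set. The same applies to \eqref{3.2}. It therefore suffices to prove both inequalities along an analytic arc $u(s)$ with $u(0)=0$, with constants depending on the arc. We may assume that $u(s)$ vanishes of finite order $e\ge1$ at $0$.

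Let $\mathcal O$ be the ring of convergent real power series in $s$. Put $\vartheta:=s\frac d{ds}$ and $X_i(s):=\pa_i\ga(u(s))$. Let $\cL\subset\mathcal O^n$ be the module generated by all $\vartheta^jX_i$, $j\ge0$. Both $\cL$ and $s\cL$ are invariant under $\vartheta$, and $V:=\cL/s\cL$ has dimension at most $n$ because $\mathcal O$ is a principal ideal domain.

Let $V_l\subset V$ be spanned by the classes of the $\vartheta^jX_i$ with $j<l$. The vectors $X_i(0)$ are independent, so $\dim V_1=k$. If $V_{l+1}=V_l$, then $V_l$ is $\vartheta$-invariant and hence equals $V$. As $k+m-1=n$, we conclude that $V_m=V$. By Nakayama's lemma, the $\vartheta^jX_i$ with $j<m$ generate $\cL$. Since $\vartheta u\in s^e\mathcal O^k$, the chain rule now shows that
\begin{equation}\label{3.3}
\cL\subset\sum_{1\le|\al|\le m}\mathcal O\,s^{e(|\al|-1)}\,\pa^\al\ga(u(s)).
\end{equation}

Next, let $X=\sum_jx_js^j\in\cL$ and let $(c_j)$ be a bounded sequence. For every polynomial $\Pi$ we have $\sum_j\Pi(j)x_js^j=\Pi(\vartheta)X\in\cL$. Choosing $\Pi$ with $\Pi(j)=c_j$ for $j<N$, we see that $\sum_jc_jx_js^j\in\cL+s^N\mathcal O^n$ for every $N$. By Krull's intersection theorem this series lies in $\cL$.

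Keeping only the constant term of $X_i$, we get $\pa_i\ga(0)\in\cL$. Moreover, $\frac d{ds}\ga(u(s))=s^{e-1}X$ with $X\in\cL$, and the choice $c_j=1/(j+e)$ gives $\ga(u(s))-\ga(0)\in s^e\cL$. Since $|u(s)|\sim|s|^e$, both inequalities follow from \eqref{3.3}.

Finally, Assumption \ref{s1.1} says that $\ga(0)=x^0$ is a linear combination of the $\pa_i\ga(0)$, which gives the last assertion.
\epf

Fix $N\ge m$. Consider the polynomials in $v\in\RR^k$ of degree at most $N$ without constant term, with the Euclidean norm of their coefficients. Let $\cP$ be the set of orthonormal $n$-tuples $P$ of such polynomials whose span contains $v_1,\dots,v_k$. This set is compact.

\begin{lemma}\label{s3.2}
There is a constant $C_0$, and for each integer $K\ge2$ a constant $c_K>0$, such that the following holds for every $P\in\cP$. Divide $[-1,1]^k$ into $K^k$ equal cubes. Then, on the concentric doubles of all but at most $C_0K^{k-1}$ of them,
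$$
\max_{1\le|\al|\le m}|\xi\cdot\pa^\al P(v)|\ge c_K|\xi|\quad\mbox{for all }\xi\in\RR^n.
$$
\end{lemma}

\pf Let $E_l(v)$ be the span of the $\pa^\al P(v)$, $1\le|\al|\le l$. On some ball the dimensions of $E_1,\dots,E_m$ are constant, and $\dim E_1=k$. If $E_{l+1}=E_l$ there, then $E_l$ is independent of $v$ and contains all derivatives of $P$. In that case $E_l=\RR^n$, because the components of $P$ are independent modulo constants. Hence $E_m=\RR^n$ on this ball.

So some $n\times n$ minor of $(\pa^\al P)_{1\le|\al|\le m}$ is a non-zero polynomial of degree at most $nN$. The $\delta$-neighborhood of the zero set of such a polynomial has volume $O(\delta)$ in a fixed ball, with a constant depending only on the degree and on $k$ (see \cite{W}). Thus the zero set meets at most $C_0K^{k-1}$ of the closed doubles. On the other doubles the inequality holds with a positive constant, uniformly in a neighborhood of $P$ in $\cP$. The compactness of $\cP$ gives $c_K$.
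\epf

\section{Estimation of the maximal operator $\M$}\label{stop}

\subsection{Proof of Theorem \ref{s1.6}}

Linear automorphisms of $\RR^n$ do not change the norm of $\M$. After a partition of unity we may thus assume that $\ga(u)=x^0+(u,\phi(u))$ near a closed cube $\Omega$, that $\om\in L^{1/\tau}(\Omega)$, and that for some $N\ge m$
\begin{equation}\label{4.1}
\max_{1\le|\al|\le N}|\xi\cdot\pa^\al\ga(u)|\ge c_0|\xi|,\qquad u\in\Omega.
\end{equation}
For $E\subset\Omega$ put $\M_Ef(x):=\sup_{t>0}\int_E|f(x-t\ga(u))|\,du$. We have to estimate $\M_\Omega$. Given $p>m+\tau$, fix $K>C_0$ so large that
\begin{equation}\label{4.2}
K^{m/p}(C_0/K)^{1-\tau/p}\le1/2.
\end{equation}

Consider a cube $R=u_R+[-r,r]^k\subset\Omega$ with $r$ small. Let $\|\xi\|_R$ be the coefficient norm of the Taylor polynomial of degree $N$ of $v\mapsto\xi\cdot(\ga(u_R+rv)-\ga(u_R))$. By \eqref{4.1} this is a Euclidean norm, and $\|\xi\|_R\gtrsim r^N|\xi|$. Choose a matrix $L_R$ with $\|L_R^{\,t}\xi\|_R=|\xi|$, so that $\|L_R\|\lesssim r^{-N}$. We write
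$$
L_R\ga(u_R+rv)=a_R+\ga_R(v),\qquad a_R:=L_R\ga(u_R).
$$
By Taylor's formula, $\ga_R=P_R+O(r)$ in $C^{m+1}([-3,3]^k)$, where $P_R\in\cP$.

For $u\in R$ and $1\le|\al|\le m$ we have $|L_R\pa^\al\ga(u)|\le Cr^{-m}$ and $|L_R\ga(u)-a_R|\le C$. Hence \eqref{1.2} implies
\begin{equation}\label{4.3}
1+|a_R|\le Cr^{-m}\inf_R(1+\om).
\end{equation}

Divide $R$ into $K^k$ equal cubes. Call those {\it bad} which correspond to the exceptional cubes of Lemma \ref{s3.2} for $P_R$, and the others {\it good}. If $r\le r_1$, where $r_1$ depends on $K$, then $\ga_R$ inherits the lower bound of that lemma, with $c_K/2$, on the doubles of the good cubes. After rescaling a good cube $R'$ to $[-1,1]^k$ and cutting off, we obtain a mapping of class $(m,B)$, with $B$ independent of $R$. Proposition \ref{s2.1}(b) and \eqref{4.3} give
\begin{equation}\label{4.4}
\|\M_{R'}\|_{L^p\to L^p}\le C|R|(1+|a_R|)^{1/p}\le Cr^{-m/p}\int_R(1+\om)^{1/p}\,du.
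\end{equation}

Generation $0$ consists of a partition of $\Omega$ into equal cubes with $r\le r_1$ and $r\sim r_1$. Generation $j+1$ consists of the bad subcubes of the cubes of generation $j$. The union $E_j$ of generation $j$ has measure at most $(C_0/K)^j|\Omega|$. Hence the good subcubes from all generations cover $\Omega$ up to a null set. By \eqref{4.4}, H\"older's inequality and \eqref{4.2},
$$
\|\M_\Omega\|_{L^p\to L^p}\le C\sum_jK^{jm/p}\int_{E_j}(1+\om)^{1/p}\,du\le C\sum_jK^{jm/p}|E_j|^{1-\tau/p}<\infty .
$$
Notice that this bound depends on $\ga$ only through $N$, $c_0$, $\|\om\|_{1/\tau}$ and finitely many derivatives of $\phi$ near $\Omega$.
\epf

\subsection{Proof of Theorem \ref{s1.2}}

The affine hull of the germ of $S$ at $x^0$ contains $x^0+T_{x^0}S$. By Assumption \ref{s1.1} it is therefore a linear subspace, say of dimension $n'$. By Fubini's theorem we may work in this subspace, which can only decrease $m$. If $n'=k$, then $\M$ is dominated by the Hardy--Littlewood operator. Otherwise $S$, being analytic, is of finite type in $\RR^{n'}$ near $x^0$. By Lemma \ref{s3.1}, Theorem \ref{s1.6} applies with $\tau=0$.
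\epf

\section{Estimation of the two-parameter operator $\M^*$}\label{two}

The following lemma uses the inclusion-exclusion device familiar from the multi-parameter theory of Ricci and Stein \cite{RS}. For $l\in\ZZ^n$, let $\mu^{(l)}$ be the image of the measure $\mu$ under $x\mapsto(2^{l_1}x_1,\dots,2^{l_n}x_n)$.

\begin{lemma}\label{s5.1}
Let $2\le p<\infty$ and $\ve>0$. Consider a family of positive measures $\mu$ of bounded mass, supported in a fixed ball. Suppose that $\|\sup_\mu|f*\mu|\|_p\le C\la^{-\ve}\|f\|_p$ whenever $f$ has spectrum in $\{|\xi|\ge\la\}$, $\la\ge1$. Then $f\mapsto\sup_{\mu,l}|f*\mu^{(l)}|$ is bounded on $L^p(\RR^n)$.
\end{lemma}

\pf We use induction on $n$, the case $n=0$ being trivial. Let $\pi_i$ be the projection which deletes $x_i$. The measures $\pi_i\mu$ satisfy the hypothesis in $\RR^{n-1}$. To see this, test on $g(\pi_ix)h(\delta x_i)$, with Schwartz functions $g$ and $h$, and let $\delta\to0$.

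Take $0\le\varphi\in C_0^\infty(\RR)$ with integral $1$, and put $\tilde\mu:=\mu*\bigotimes_{i=1}^n(\delta_0-\varphi)$. Each term in the expansion of $\mu-\tilde\mu$ contains the convolution of $\mu$ with $\varphi$ in some variable $x_i$. This convolution is at most $C\,\pi_i\mu\otimes{\bf 1}_{[-C,C]}(x_i)\,dx_i$. Such terms are controlled by the induction hypothesis and one-dimensional Hardy--Littlewood operators.

Let $f_j$, $j\in\ZZ^n$, be the pieces of $f$ in a product Littlewood--Paley decomposition, so that $\sum_j\|f_j\|_p^p\le C\|f\|_p^p$. Convolution of $f_j$ with $\bigotimes_i(\delta_0-\varphi)$ gains the factor $\prod_i\min\{1,2^{j_i}\}$. If $\max j_i>0$, we then apply the hypothesis. Otherwise we use that $|g*\mu|\le C|g|*w_1$ for $g$ with spectrum in a fixed ball. Thus
$$
\big\|\sup_\mu|f_j*\tilde\mu|\big\|_p\le C2^{-\ve'|j|}\|f_j\|_p
$$
for some $\ve'>0$. By scaling, $\|\sup_{\mu,l}|f_{j-l}*\tilde\mu^{(l)}|\|_p\le C2^{-\ve'|j|}\|f\|_p$, and we sum in $j$.
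\epf

\noindent{\bf Proof of Theorem \ref{s1.5}.} As before we may assume that the germ of $S$ lies in no hyperplane. After a linear change of coordinates, $\ga(u)=(u,\phi(u))$, and the lowest order homogeneous parts $P_i$ of the components $\ga_i$ are linearly independent. Let $d_i\ge1$ be their degrees and put
$$
\ga^j(u):=\big(2^{jd_i}\ga_i(2^{-j}u)\big)_{i=1}^n=P(u)+O(2^{-j}),\qquad j\ge j_0.
$$
The error estimate holds in $C^\infty([-3,3]^k)$. Let $\mu^j_t$ be the image of $\psi(u)\,du$ under $t\ga^j$. Then $\M^*$ is dominated by the operator of Lemma \ref{s5.1} for the family $\{\mu_t^j:j\ge j_0,\ 1\le t\le2\}$. It remains to check the hypothesis of that lemma for $p>m$.

If $j_0$ is large, the $\ga^j$ satisfy \eqref{4.1} uniformly on $[-2,2]^k$. By \eqref{3.1}, their functions $\om$ are uniformly bounded. So by Section \ref{stop}, the operators $\sup_{1\le t\le2}|f*\mu_t^j|$ are uniformly bounded on $L^p$ for every $p>m$.

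Let $f$ have spectrum where $|\xi|\sim\la$. Proposition \ref{s2.1}(a), with $N$ in place of $m$, gives a gain $\la^{-\ve}$ on $L^p$ for $p>N$. By interpolation, such a gain holds for each $p>m$, uniformly in $j$. Finally, let $J\ge j_0$ be minimal with $2^J\ge\la^{n+2}$. For $j\ge J$ we have
$$
|f*\mu_t^j(x)-f*\mu_t^J(x)|\le C2^{-J}\sup_{|y|\le C}|\nabla f(x-y)|\le C\la^{-1}|f|*w_1(x).
$$
The supremum over $j$ therefore costs only a factor $O(\log(2+\la))$. Summation over dyadic $\la$ gives the hypothesis.
\epf

\section{Proof of Proposition \ref{s2.2}}\label{core}

Here again $m\ge2$ is arbitrary and $q=m+1$. For a large exponent $Q>q$, put
$$
\Phi(F,G):=|F|^QG^{q-Q},\qquad F\in\mathbb C,\ G>0.
$$
This function is convex, being the $q$-th power of the non-negative convex function $G\,|F/G|^{Q/q}$.

\subsection{An estimate for sums with little cancellation}

The next lemma improves on Jensen's inequality for $\Phi$ when the summands oscillate relative to each other.

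\begin{lemma}\label{s6.1}
For $M\ge1$ there is a $\ka_0=\ka_0(M)>0$ with the following property. Let $1\le d\le m$ and $A\ge1$, and let $K$ be a sufficiently large integer. For $1\le j,l\le K$, let $F_j$ be bounded smooth functions and $G_j$ positive smooth functions on $\RR^{n+1}$, let $v_j\in\RR^{n+1}$, and let $1\le W_{jl}\le AK^m$. Assume that for all $z\in\RR^{n+1}$:
\begin{enumerate}
\item[(i)] the spectrum of $\tau\mapsto F_l(z+\tau v_j)$ lies within distance $W_{jl}$ of $(j-l)^d$;
\item[(ii)] $G_l(z+\tau v_j)\le(1+W_{jl}|\tau|)^MG_l(z)$ for all $\tau\in\RR$;
\item[(iii)] $W_{jj}\le A$, $\pa_{v_j}^2G_j\le AG_j$, and $W_{jl}\le\ka_0|j-l|^d$ if $|j-l|\ge A$.
\end{enumerate}
Put $F:=\frac1K\sum F_j$ and $G:=\frac1K\sum G_j$. Then for $Q\ge Q_0(K,A,M,m)$,
$$
\int\Phi(F,G)\,dz\le C(\log K)^3K^{-d}\cdot\frac1K\sum_j\int\Phi(F_j,G_j)\,dz,
$$
where $C$ depends only on $A$, $M$ and $m$.
\end{lemma}

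\pf We abbreviate $\ell:=\log K$, $\theta:=q/Q$, $\Phi:=\Phi(F,G)$, $\Phi_j:=\Phi(F_j,G_j)$ and $J:=\frac1K\sum\int\Phi_j$. The complement of $E:=\{K^q\Phi>\sum\Phi_j\}$ contributes at most $K^{-m}J$. So we need only integrate over $E$.

\medskip
{\bf Step 1. On $E$ most phases agree.} At $z\in E$ put
$$
\pi_j:=\frac{G_j}{KG},\qquad\zeta_j:=\frac{F_j/G_j}{F/G}.
$$
Then $\sum\pi_j=\sum\pi_j\zeta_j=1$ and $\Phi_j=(K\pi_j)^q|\zeta_j|^Q\Phi$. The definition of $E$ gives $|\zeta_j|\le\pi_j^{-\theta}$. Hence the numbers $\pi_j^{-\theta}-\operatorname{Re}\zeta_j$ are non-negative. By concavity,
$$
\sum_j\pi_j(\pi_j^{-\theta}-\operatorname{Re}\zeta_j)\le K^\theta-1\le2\theta\ell .
$$
Call $j$ {\it aligned} at $z$ if $\pi_j\ge K^{-2}$ and $\pi_j^{-\theta}-\operatorname{Re}\zeta_j\le\ell^3/Q$. The other indices have total $\pi$-mass at most $1/K+2q/\ell^2\le1/(8\ell)$. For aligned $j$ we have $|\zeta_j|\le K^{2\theta}$ and $\operatorname{Re}\zeta_j\ge1-\ell^3/Q$, whence
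\begin{equation}\label{6.1}
|\zeta_j-1|\le\ell^2Q^{-1/2}.
\end{equation}

Let $\Delta(z)$ be the least number of consecutive indices of total mass at least $1-1/(2\ell)$. Let $\cG$ be the set of aligned indices in such a block. Its complement has mass $\delta\le1/\ell$, and so
$$
\sum_{j\notin\cG}\pi_j|\zeta_j|\le K^\theta\delta^{1-\theta}\le\delta+\theta K^\theta\delta^{1-\theta}\log(K/\delta)\le\delta+C\theta .
$$
Thus $\sum_{\cG}\pi_j|\zeta_j|\ge(1-C\theta)\sum_\cG\pi_j$. Jensen's inequality gives $\sum_\cG\pi_j|\zeta_j|^{1/\theta}\gtrsim1$, and H\"older's inequality then gives $\sum_\cG\pi_j^q|\zeta_j|^Q\gtrsim\Delta^{-m}$. In other words,
\begin{equation}\label{6.2}
\Phi\le C\Big(\frac\Delta K\Big)^m\frac1K\sum_{j\ \rm aligned}\Phi_j\qquad\mbox{on }E.
\end{equation}

{\bf Step 2. Pointwise Bernstein inequalities.} Fix $j,l$. Write $W:=W_{jl}$ and $h(\tau):=e^{-i(j-l)^d\tau}F_l(z+\tau v_j)$. By (i), $h$ has spectrum in $[-W,W]$. So for $|\tau|\le1/W$,
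$$
\frac{|h'(\tau)|}W+\frac{|h''(\tau)|}{W^2}\le F^*_{jl}(z):=C_M\int|F_l(z+sv_j/W)|\,(1+|s|)^{-M-2}\,ds .
$$
By (ii) and Minkowski's inequality, $\|F_{jl}^*G_l^{\theta-1}\|_Q\le C_1\|F_lG_l^{\theta-1}\|_Q$, where $C_1=C_1(M)$. The set $Z_{jl}:=\{F_{jl}^*>2C_1|F_l|\}$ therefore satisfies $\int_{Z_{jl}}\Phi_l\le2^{-Q}\int\Phi_l$.

If $l$ is aligned at $z$, then $\Phi\le K^qe^{2\ell^2\sqrt Q}\Phi_l$ by \eqref{6.1}. Hence the points of $E$ which lie in some $Z_{jl}$ with $l$ aligned contribute at most $K^{q+2}e^{2\ell^2\sqrt Q}2^{-Q}J$. For large $Q$ this is at most $K^{-m}J$. Let $E'$ be the rest of $E$. If $z\in E'$, $l$ is aligned at $z$ and $|\tau|\le2Q^{-1/2}$, then for every $j$
\begin{equation}\label{6.3}
F_l(z+\tau v_j)=F_l(z)\,e^{i(j-l)^d\tau}(1+\epsilon),\qquad|\epsilon|\le2C_1W_{jl}|\tau|\le\tfrac14 .
\end{equation}
We choose $\ka_0:=1/(16C_1)$.

\medskip
{\bf Step 3.} For dyadic $D\le K$, let $E_{j,D}$ be the set of $z\in E'$ at which $j$ is aligned and $D\le\Delta(z)<2D$. We claim that
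\begin{equation}\label{6.4}
\int_{E_{j,D}}\Phi_j\le C\ell^2D^{-d}\int\Phi_j .
\end{equation}
We may assume that $D$ is large compared with $A$ and $C_1A$.

Suppose that $z$ and $z'=z+\tau v_j$ both lie in $E_{j,D}$, where $|\tau|\le2Q^{-1/2}$. By the definition of $\Delta$, the indices with $|l-j|\ge D/4$ have mass greater than $1/(2\ell)$ at $z$. By (ii), $\pi_l(z)\le2\pi_l(z')$ for all $l$, if $Q$ is large. So the indices which fail to be aligned at $z$ or at $z'$ have mass at most $3/(8\ell)$ at $z$. Thus some $l$ with $|l-j|\ge D/4$ is aligned at both points.

By \eqref{6.1}, the argument of $F_l/F_j$ is $O(\ell^2Q^{-1/2})$ at both points. We compare this with \eqref{6.3}, applied to $F_l$ and to $F_j$. All angles involved are small for large $Q$, and we obtain
$$
|j-l|^d|\tau|\le C\ell^2Q^{-1/2}+4C_1(W_{jl}+A)|\tau|.
$$
By (iii) the last term is at most half of the left-hand side. Hence
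\begin{equation}\label{6.5}
|\tau|\le C\ell^2D^{-d}Q^{-1/2}.
\end{equation}

On the other hand, let $z\in E_{j,D}$ and $\varphi(\tau):=\log\Phi_j(z+\tau v_j)$. For $|\tau|\le Q^{-1/2}$, Step 2 with $l=j$ bounds the second derivative of $\log|F_j(z+\tau v_j)|$ by a constant. By (iii), the second derivative of $\log G_j(z+\tau v_j)$ is at most $A$. Therefore $\varphi''\ge-CQ$, and $\varphi(\tau)+\varphi(-\tau)\ge2\varphi(0)-C$ in this range. Consequently
$$
\Phi_j(z)\le CQ^{1/2}\int_{|\tau|\le Q^{-1/2}}\Phi_j(z+\tau v_j)\,d\tau .
$$
Integrating over $E_{j,D}$, we get
$$
\int_{E_{j,D}}\Phi_j\le CQ^{1/2}\int\Phi_j(y)\,\big|\{|\tau|\le Q^{-1/2}:y-\tau v_j\in E_{j,D}\}\big|\,dy .
$$
The diameter of the set in braces is bounded by \eqref{6.5}, and \eqref{6.4} follows.

Since $d\le m$, the estimates \eqref{6.2} and \eqref{6.4} give
$$
\int_{E'}\Phi\le C\ell^2\sum_D(D/K)^mD^{-d}J\le C\ell^3K^{-d}J.
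$$
\epf

\subsection{Iteration}

Let $\ka>0$ be a small constant, to be fixed below, and write $\langle y\rangle:=1+|y|$. We take a smooth partition of unity on $\RR$ by bump functions adapted to intervals of the form $\{y:|y-y_0|\le\ka\langle y_0\rangle\}$. We apply it to each of the variables $\xi\cdot\ga^{(l)}(s)$, $1\le l\le m$. This splits $f$ into $O((\log\la)^m)$ families $f^b$, $b=(b_1,\dots,b_m)$, such that
$$
|\xi\cdot\ga^{(l)}(s)-b_l|\le\ka\langle b_l\rangle\quad\mbox{on the spectrum of }f^b_s .
$$
By \eqref{2.2}, $\max_l\langle b_l\rangle\sim\la$. It suffices to treat a single $b$.

Choose strictly positive functions $h_s\ge|f_s|$ with $\|h\|\le2\|f\|$, and put
\begin{gather*}
g_s(x):=\int_{\RR^m}h_s\Big(x-\sum_l\tau_l\ga^{(l)}(s)\Big)\prod_lw_{\ka\langle b_l\rangle}(\tau_l)\,d\tau,\\
F_s(x,t):=\chi(t)f_s^b(x-t\ga(s)),\qquad G_s(x,t):=w_1(t)\,(g_s*w_\la)(x-t\ga(s)).
\end{gather*}
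Then $\|g\|\le C\|f\|$ and $|F_s|\le CG_s$. For an interval $I'\subset I$, let $F_{I'}$ and $G_{I'}$ be the averages of $F_s$ and $G_s$ over $s\in I'$. We shall prove that, for a suitable $Q$,
\begin{equation}\label{6.6}
\int\Phi(F_I,G_I)\,dz\le C\la^{-1+\ve}\|f\|^q.
\end{equation}
This implies the proposition. Indeed, $|F_I|\le\eta G_I+H$ with $H:=|F_I|{\bf 1}_{\{|F_I|>\eta G_I\}}$, and $H^q\le\eta^{q-Q}\Phi(F_I,G_I)$.

Let $|s'-s|\le\varrho$ and $v:=(\ga(s'),1)$. Translation by $\tau v$ changes $x-t\ga(s)$ by $\tau$ times
$$
\ga(s')-\ga(s)=\sum_{l=1}^m\ga^{(l)}(s)\frac{(s'-s)^l}{l!}+O(\varrho^{m+1}).
$$
Put $e(\varrho):=1+\la\varrho^{m+1}+\ka\sum_l\langle b_l\rangle\varrho^l$. Then the spectrum of $\tau\mapsto F_s(z+\tau v)$ lies within distance $Ce(\varrho)$ of $\sum_lb_l(s'-s)^l/l!$. Moreover, by \eqref{2.1}, with $M:=2(n+m+1)$,
\begin{equation}\label{6.7}
G_s(z+\tau v)\le(1+Ce(\varrho)|\tau|)^MG_s(z),\qquad|\pa_v^2G_s|\le Ce(\varrho)^2G_s .
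\end{equation}
These constants do not depend on $\ka$.

We call a length $r\le|I|/K$ {\it regular} if there is a $d\in\{1,\dots,m\}$ such that
$$
1+\la\varrho^{m+1}+\sum_{l\ne d}\langle b_l\rangle\varrho^l\le\ka|b_d|\varrho^d\quad\mbox{for }r\le\varrho\le Kr.
$$
Suppose that $r$ is regular. Divide an interval $I'$ of length $Kr$ into consecutive intervals $I_j$ of length $r$, with centers $s_j$, and put $v_j:=d!\,(b_dr^d)^{-1}(\ga(s_j),1)$. We apply the preceding remarks with $s'=s_j$, $s\in I_l$ and $\varrho=(1+|j-l|)r$. They show that $F_{I_j}$ and $G_{I_j}$ satisfy conditions (i) and (ii) of Lemma \ref{s6.1}, with
$$
W_{jl}=C\big(\ka(1+|j-l|)^d+(1+|j-l|)^{d-1}\big).
$$
If we fix $\ka$ small and then $A$ large, independently of $K$ and $\la$, condition (iii) holds as well.

Now let
$$
\Lambda(\varrho):=\max\{1,\langle b_1\rangle\varrho,\dots,\langle b_m\rangle\varrho^m,\la\varrho^{m+1}\}.
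$$
For regular $r$ we have $\Lambda(r)/\Lambda(Kr)=K^{-d}$. So the lemma gives
\begin{equation}\label{6.8}
\int\Phi(F_{I'},G_{I'})\le C(\log K)^3\frac{\Lambda(r)}{\Lambda(Kr)}\cdot\frac1K\sum_j\int\Phi(F_{I_j},G_{I_j}).
\end{equation}
If $r$ is not regular, then by the convexity of $\Phi$ the same inequality holds with $K^{m+1}$ in place of $C(\log K)^3$.

We iterate \eqref{6.8} for $r=|I|K^{-1},|I|K^{-2},\dots$ until $\Lambda(r)=1$. This takes at most $\log\la/\log K+O(1)$ steps. Only $O(1)$ of these lengths fail to be regular. Indeed, the monomials in $\Lambda$ have distinct degrees, so that any two of them are comparable only on a bounded range of $\log\varrho$. Also, $\la\varrho^{m+1}$ can dominate only if $\varrho\gtrsim1$, because $\max\langle b_l\rangle\sim\la$.

The quotients in \eqref{6.8} multiply to $1/\Lambda(|I|)\sim1/\la$. On the intervals of the last generation we use convexity once more, and arrive at
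$$
\int\Phi(F_I,G_I)\,dz\le C_K\big(C(\log K)^3\big)^{\log\la/\log K}\la^{-1}\int_I\int\Phi(F_s,G_s)\,dz\,ds .
$$
Since $\Phi(F_s,G_s)\le C^QG_s^q$, the last integral is at most $C_Q\|f\|^q$. Choosing first $K$ with $C(\log K)^3\le K^\ve$, and then $Q$ as in Lemma \ref{s6.1}, we obtain \eqref{6.6}.
\epf

\section{Proof of the remaining statements in the Introduction}\label{rest}

\subsection{Proof of Proposition \ref{s1.3}}

We use the test functions behind \eqref{1.1}. Suppose that $\ga(s,y)$, $y\in\RR^{k-1}$, parametrizes $S$ near a point $\ga(0,0)$ at which $\rho>0$, and that for some $\xi\in\RR^n$ and $N\ge2$
\begin{equation}\label{7.1}
|1-\xi\cdot\ga(s,y)|\le C|s|^N .
\end{equation}
Let $g(\tau):=|\tau|^{-1/N}/\log(1/|\tau|)$ for small $|\tau|$, with $g(0):=\infty$, and let $g:=0$ otherwise. The function $f(x):=g(\xi\cdot x){\bf 1}_{\{|x|<R\}}$ lies in $L^N$. If $R$ is large and $x$ lies in a fixed ball on which $\xi\cdot x\sim1$, the choice $t=\xi\cdot x$ gives
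$$
\M f(x)\gtrsim\int_{|s|\ll1}g(C|s|^N)\,ds=\infty .
$$
By monotone approximation, $\M$ is unbounded on $L^N$. Since it is bounded on $L^\infty$, it is unbounded for all $p\le N$.

In (a), the Wronskian $\det(\ga,\ga',\dots,\ga^{(n-1)})$ does not vanish identically. At a parameter $s_0$ where it is non-zero and $\rho>0$, choose $\xi$ with $\xi\cdot\ga(s_0)=1$ and $\xi\cdot\ga^{(l)}(s_0)=0$ for $1\le l<n$. Then \eqref{7.1} holds around $s_0$ with $N=n$.

For (b), apply the same argument to $\ga(s,y):=(s,s^2,\dots,s^m,y)$, with $x^0=0$ and $N=m$.

For (c), take the graph $x_3=x_2^N+\varphi(x_1)$. Here $\varphi$ is smooth, flat at $0$, and equal to non-zero constants on a sequence of intervals which accumulate at $0$. Over each of these intervals, \eqref{7.1} holds with $s=x_2$.
\epf

\subsection{Proof of Corollary \ref{s1.7}}

After a rotation, $\ga(u)=x^0+(u,\phi(u))$ with $\phi(0)=0$ and $\nabla\phi(0)=0$. By hypothesis, $|\phi|^{-1/\tau}$ is integrable near $0$. In particular $\phi\not\equiv0$, and $S$ is of finite type. \L ojasiewicz' gradient inequality \cite{Lo} implies that $|g|\le C|\nabla g|$ near any zero of an analytic function $g$. Applied to $\phi$ and to its first derivatives, it gives $|\phi|\le C|\nabla^2\phi|$ near $0$. Clearly
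$$
|\xi|\le C\big(1+|\nabla^2\phi(u)|^{-1}\big)\sum_{1\le|\al|\le2}|\xi\cdot\pa^\al\ga(u)| .
$$
Hence $\om\le C/|\phi|\in L^{1/\tau}$, and Theorem \ref{s1.6} applies.
\epf

\begin{thebibliography}{99}

\bibitem{BGHS} D.~Beltran, S.~Guo, J.~Hickman and A.~Seeger, Sharp $L^p$ bounds for the helical maximal function, {\it Amer. J. Math.} 147 (2025).

\bibitem{B} J.~Bourgain, Averages in the plane over convex curves and maximal operators, {\it J. Analyse Math.} 47 (1986), 69--85.

\bibitem{BLMW} S.~Buschenhenke, W.~Li, D.~M\"uller and H.~Wang, $L^p$-estimates for maximal averages along mixed homogeneous hypersurfaces in $\RR^3$, arXiv:2608.22012.

\bibitem{DJ} S.~Dyatlov and L.~Jin, Dolgopyat's method and the fractal uncertainty principle, {\it Anal. PDE} 11 (2018), 1457--1485.

\bibitem{GMO} S.~Gan, D.~Maldague and C.~Oh, Sharp local smoothing estimates for curve averages, arXiv:2507.09696.

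\bibitem{GOS} S.~Gan, C.~Oh and J.~Shin, Sharp helical maximal estimates in all dimensions, arXiv:2610.37250.

\bibitem{GL} R.~G\'erard and A.~H.~M.~Levelt, Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires, {\it Ann. Inst. Fourier} 23 (1973), 157--195.

\bibitem{GSW} L.~Guth, N.~Solomon and H.~Wang, Incidence estimates for well spaced tubes, {\it Geom. Funct. Anal.} 29 (2019), 1844--1863.

\bibitem{H} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, {\it Ann. of Math.} 180 (2014), 773--822.

\bibitem{IKM} I.~A.~Ikromov, M.~Kempe and D.~M\"uller, Sharp $L^p$-estimates for maximal operators associated to hypersurfaces in $\RR^3$ for $p>2$, arXiv:0706.1006; revised version in {\it Acta Math.} 204 (2010), 151--271.

\bibitem{IT} I.~A.~Ikromov and G.~Toshpulatov, Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\RR^4$ with vanishing Gaussian curvature, arXiv:2602.18163.

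\bibitem{IS} A.~Iosevich and E.~Sawyer, Oscillatory integrals and maximal averages over homogeneous surfaces, {\it Duke Math. J.} 82 (1996), 103--141.

\bibitem{IS2} A.~Iosevich and E.~Sawyer, Maximal averages over surfaces, {\it Adv. Math.} 132 (1997), 46--119.

\bibitem{KLO} H.~Ko, S.~Lee and S.~Oh, Maximal estimates for averages over space curves, {\it Invent. Math.} 228 (2022), 991--1035.

\bibitem{LW} W.~Li and H.~Wang, $L^p(\RR^3)$-estimates for maximal averages along mixed homogeneous hypersurfaces with vanishing Hessian, arXiv:2611.19399.

\bibitem{Lo} S.~\L ojasiewicz, {\it Ensembles semi-analytiques}, IHES lecture notes, 1965.

\bibitem{MR} G.~Marletta and F.~Ricci, Two-parameter maximal functions associated with homogeneous surfaces in $\RR^n$, {\it Studia Math.} 130 (1998), 53--65.

\bibitem{MRZ} G.~Marletta, F.~Ricci and J.~Zienkiewicz, Two-parameter maximal functions associated with degenerate homogeneous surfaces in $\RR^3$, {\it Studia Math.} 130 (1998), 67--75.

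\bibitem{Oh} S.~Oh, Maximal estimates for averages over degenerate hypersurfaces, arXiv:2501.00858.

\bibitem{RS} F.~Ricci and E.~M.~Stein, Multiparameter singular integrals and maximal functions, {\it Ann. Inst. Fourier} 42 (1992), 637--670.

\bibitem{So} C.~D.~Sogge, Maximal operators associated to hypersurfaces with one nonvanishing principal curvature, in {\it Fourier analysis and partial differential equations}, CRC Press, 1995, 317--323.

\bibitem{St} E.~M.~Stein, Maximal functions. I. Spherical means, {\it Proc. Nat. Acad. Sci. U.S.A.} 73 (1976), 2174--2175.

\bibitem{SW} E.~M.~Stein and S.~Wainger, Problems in harmonic analysis related to curvature, {\it Bull. Amer. Math. Soc.} 84 (1978), 1239--1295.

\bibitem{W} R.~Wongkew, Volumes of tubular neighbourhoods of real algebraic varieties, {\it Pacific J. Math.} 159 (1993), 177--184.

\bibitem{Z} E.~Zimmermann, {\it On $L^p$-estimates for maximal averages over hypersurfaces not satisfying the transversality condition}, doctoral thesis, Kiel, 2014.

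\end{thebibliography}

\end{document}
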